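\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[2]{\medskip\noindent\textbf{#1.} \emph{#2}}

\title{Convergence or quantized bubbling for global solutions of the fully parabolic Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The fully parabolic Keller--Segel system is a gradient flow whose equilibria solve Liouville type mean-field equations. We determine the asymptotic behaviour of all its global solutions on a closed surface, with no assumption on symmetry, mass or energy. Either the solution converges to an equilibrium, or its mass is $8\pi k$ and it concentrates at $k$ distinct points, which approach the critical set of a Kirchhoff--Routh function. On bounded planar domains we prove that every global solution converges unless its mass is a multiple of $4\pi$.
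\end{abstract}

\section{Introduction}

On a closed connected surface $(M,g)$, consider the system
\begin{equation}\label{KS}
u_t=\dv(\nabla u-u\nabla v),\qquad \tau v_t=\Delta v-av+u-\beta ,
\end{equation}
where $\tau>0$, $a\ge0$ and $\beta$ is a smooth function with $\lambda:=\int_M\beta>0$. Solutions will be smooth and satisfy $u>0$, $\int_Mu=\lambda$, $\int_Mv=0$. For constant $\beta$ this is the chemotaxis model of Keller and Segel \cite{KS}, with the mean value of the chemical signal subtracted.

System \eqref{KS} is a gradient flow of the free energy
\[
\F(u,v)=\int_M\Big(u\log u-(u-\beta)v+\tfrac12|\nabla v|^2+\tfrac a2v^2\Big),
\]
which decreases at the rate
\[
-\frac{d\F}{dt}=\D:=\int_Mu|\nabla(\log u-v)|^2+\tau\int_Mv_t^2 .
\]
Minimizing $\F$ in $u$ gives, up to a constant, the Liouville type functional
\[
J_\lambda(v)=\frac12\int_M(|\nabla v|^2+av^2)+\int_M\beta v-\lambda\log\int_Me^v ,
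\]
and the equilibria of \eqref{KS} correspond to its critical points. If $M$ has unit area, $a=0$ and $\beta=\lambda+\Delta\log h$, then $v$ is critical exactly when $\tilde v=v-\log h$ solves
\begin{equation}\label{MF}
-\Delta\tilde v=\lambda\Big(\frac{he^{\tilde v}}{\int_Mhe^{\tilde v}}-1\Big).
\end{equation}

Let $G_a$ be the Green's function of $-\Delta+a$ on functions of zero mean, and let $R_a(x)=\lim_{y\to x}\big(G_a(x,y)+\frac1{2\pi}\log d(x,y)\big)$. On unordered $k$-tuples of distinct points define the \emph{Kirchhoff--Routh function}
\[
\HH_k(x_1,\dots,x_k)=c_k+8\pi\sum_j(G_a\beta)(x_j)-32\pi^2\Big(\sum_jR_a(x_j)+\sum_{i\ne j}G_a(x_i,x_j)\Big),
\]
with $c_k=8\pi k(\log8-1)-\frac12\int_M\beta\,G_a\beta$. Blowing-up sequences of solutions of \eqref{MF} obey three rules \cite{BM,LS,Li,ChL}: the mass is quantized, bubbles do not cluster, and their positions are critical for $\HH_k$. For Palais--Smale sequences the first rule was proved by Malizia \cite{Mal} under a Morse index bound, and then by Malchiodi, Malizia and Martinazzi \cite{MMM} in general. The latter paper also shows that the second rule fails, even for errors tending to zero in $L^p$ with $p<2$.

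We prove that all three rules hold along the flow.

\begin{thm}\label{main}
Let $(u,v)$ be a solution of \eqref{KS} on $M\times(0,\infty)$. Then $\F$ tends to a finite limit $\F_\infty$ as $t\to\infty$, and one of the following holds:
\begin{enumerate}
\item[(i)] $(u(t),v(t))$ converges smoothly to an equilibrium;
\item[(ii)] $\lambda=8\pi k$ with $k\in\N$, and the weak limit points of $u(t)$ as $t\to\infty$ are the measures $8\pi\sum_{j=1}^k\delta_{x_j}$, where $\{x_1,\dots,x_k\}$ ranges over a compact connected set of critical points of $\HH_k$ at the level $\F_\infty$. In particular the $x_j$ are distinct.
\end{enumerate}
\end{thm}

If the critical points of $\HH_k$ are isolated, $u(t)$ therefore has a limit in both cases. Alternative (ii) does occur, see Remark \ref{occurs}. The quantization also holds in the presence of a boundary, and so in the classical setting of the model.

\begin{thm}\label{domain}
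Let $M$ be a compact connected surface with smooth boundary, for instance a bounded planar domain, and let $(u,v)$ be a global solution of \eqref{KS} with Neumann conditions. Either $(u,v)$ converges smoothly to an equilibrium, or along some $t_n\to\infty$ the density tends to a finite sum of atoms, with masses in $8\pi\N$ in the interior and in $4\pi\N$ on $\partial M$. In particular, if $\lambda\notin4\pi\N$, every solution either converges or blows up in finite time.
\end{thm}

Let us compare this with what is known for planar domains. Solutions are bounded when $\lambda<4\pi$ \cite{NSY}, and bounded solutions converge \cite{FLP}. For $\lambda>4\pi$, $\lambda\notin4\pi\N$, Horstmann and Wang \cite{HW} and Senba and Suzuki \cite{SS1} showed that data of low energy give unbounded solutions, without deciding whether the blow-up time is finite. By Theorem \ref{domain} it is. For radial solutions, finite time blow-up has been obtained by direct construction \cite{HV} and by bounding $-\F$ in terms of $\D$ \cite{Win,Miz}. Quantization in infinite time is known for the parabolic-elliptic system $\tau=0$ \cite{SS2,Suz}. There $v$ is the potential of $u$, and the symmetry of the Green's function makes all moments of $u$ Lipschitz in time. This tool is lost when $\tau>0$; see \cite{NSS} for partial results and \cite{Soga} for a recent account of the problem.

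\medskip

There are two main difficulties. First, $\F$ is unbounded below when $\lambda>8\pi$, so a global trajectory is not known to contain any Palais--Smale sequence. Second, a bubble of width $\eps$ moving at unit speed dissipates energy at a rate of order $\log(1/\eps)$. Very thin bubbles are thus almost frozen wherever they are, and the smallness of $\D$ says nothing about their position.

We handle both by bounding $u$ from \emph{below}. At each time one has $-\F\le C\log(2+(1+\D)/\min u)$, and a Harnack type argument controls $\min u$ by the energy dissipated so far. Together these show that $-\F$ and $-\log\min u$ grow at most linearly at typical times, which suffices for Theorem \ref{domain}. The core of the paper is Proposition \ref{width}: a bubble which is much thinner than a power of $\min u$ would have to absorb more mass than it can hold. Hence $\log(1/\eps)\le Ct$ at typical times. Since $\int^\infty dt/t=\infty$, this is just enough to prevent freezing.

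\subsection*{Comparison with the harmonic map flow and some open questions}

For the harmonic map flow on a surface the energy is nonnegative, so every global solution contains a Palais--Smale sequence with tension vanishing in $L^2$ \cite{Str}. Theorem \ref{main} gives the same starting point for \eqref{KS}, and it locates the bubbles as well. Two natural points are not settled here.

\medskip\noindent\textbf{Question:} does the full description (ii) hold when $\partial M\ne\emptyset$? The curvature of the boundary produces a term of leading order in Section \ref{secwidth}.

\medskip\noindent\textbf{Question:} for $k\ge2$, which critical points of $\HH_k$ attract some solution?

\medskip

Sections \ref{seccc} and \ref{secprofile} contain estimates at a fixed time, and Section \ref{secpos} the lower bounds on $u$. Theorem \ref{domain} is proved in Section \ref{secquant}. Section \ref{secwidth} bounds the width of the bubbles, and Section \ref{secend} completes the proof of Theorem \ref{main}.

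\begin{notation}
From now on $(u,v)$ is a global solution, smooth up to $t=0$ after a shift of time. Constants $C,c>0$ may depend on it, but not on $t$. The \emph{mass} of a set is the integral of $u$ over it, and a bar denotes a mean value. We write $\Gamma(x)=-\frac1{2\pi}\log|x|$ and
\[
D=2+\D,\qquad S=D+\|\nabla v\|_2^2,\qquad L(t)=\int_M\log_+\frac1{u(t)} .
\]
\end{notation}

\section{Concentration-compactness}\label{seccc}

\begin{lemma}\label{weak}
For all $t\ge0$ and all measurable $A\subset M$ one has $\int_A|\nabla v|\le C|A|^{1/2}$.
\end{lemma}

\begin{proof}
The (Neumann) heat semigroup satisfies $\|\nabla e^{s\Delta}\phi\|_1\le Cs^{-1/2}\|\phi\|_1$ and $\|\nabla e^{s\Delta}\phi\|_\infty\le Cs^{-3/2}\|\phi\|_1$. Duhamel's formula gives
$\int_A|\nabla v|\le C|A|+C\int_0^\infty\min\{s^{-1/2},|A|s^{-3/2}\}\,ds$.
\end{proof}

Thus $|\{|\nabla v|>s\}|\le Cs^{-2}$. Consequently $\nabla v$ is bounded in $L^q$ for $q<2$, $v$ is bounded in $L^q$ for $q<\infty$, and
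\begin{equation}\label{logint}
\int_A|\nabla v|^2\le C\log\big(2+\|\nabla v\|_{L^4(A)}\big).
\end{equation}

If $\partial M\ne\emptyset$, we now pass to the double of $M$ and extend $u,v,\beta$ evenly. This gives a classical solution of mass $2\lambda$ on a closed surface whose metric, in isothermal coordinates, has a Lipschitz conformal factor. In both cases every point is the centre of an isothermal chart $B_{20}\subset\R^2$ with $g=\omega|dx|^2$ and $\|\log\omega\|_{C^{0,1}}\le C$. Further smoothness of $\omega$ is used only in Lemma \ref{expansion} and Sections \ref{secwidth}--\ref{secend}.

Put $f=-\Delta v-u=-\tau v_t-av-\beta$. Using $\F(t)\le\F(0)$ for the last inequality, we have
\begin{equation}\label{basic}
\|f\|_2^2\le CD,\qquad\|u\|_{H^{-1}}^2\le CS,\qquad\int_Mu\log(2+u)\le CS .
\end{equation}
The first equation in \eqref{KS} gives, for Lipschitz $\phi$,
\begin{equation}\label{speed}
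\Big|\frac d{dt}\int_M\phi u\Big|\le\sqrt\D\,\Big(\int_Mu|\nabla\phi|^2\Big)^{1/2}.
\end{equation}

\begin{defin}
A pair $(\rho,v)$ on a disc $B\subset\R^2$ is \emph{admissible} if $\rho>0$ is Lipschitz, $v$ is $C^2$, $\int_B\rho\le C_0$ and $\int_A|\nabla v|\le C_0|A|^{1/2}$ for all $A\subset B$, with $C_0$ fixed. We then write $f=-\Delta v-\rho$ and define the \emph{defect} $\gamma\ge0$ by
\[
\gamma^2=\int_B\Big(\frac{|\nabla\rho-\rho\nabla v|^2}\rho+f^2\Big).
\]
\end{defin}

In a chart, $(\omega u(t),v(t))$ is admissible with $\gamma^2\le CD$. The rescaled pair $(r^2\rho(r\,\cdot),v(r\,\cdot))$ is admissible with defect $r\gamma$.

\begin{lemma}\label{small}
There is $m_0\in(0,1)$ such that any admissible pair on $B_{2r}$ with $\int\rho\le m_0$ satisfies $\int_{B_r}(\rho^2+|\nabla\sqrt\rho|^2)\le C(\gamma^2+r^{-2})$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff between $B_r$ and $B_{2r}$. Expanding the square and integrating by parts,
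\[
\int\zeta^2\big(4|\nabla\sqrt\rho|^2+\rho|\nabla v|^2\big)=\int\zeta^2\frac{|\nabla\rho-\rho\nabla v|^2}\rho+2\int\zeta^2\rho(\rho+f)-4\int\rho\zeta\nabla\zeta\cdot\nabla v .
\]
So $4\int\zeta^2|\nabla\sqrt\rho|^2\le\gamma^2+3\int\zeta^2\rho^2+Cr^{-2}$. We conclude with Sobolev's inequality
$\int\zeta^2\rho^2\le C(\int|\nabla(\zeta\rho)|)^2\le Cm_0(\int\zeta^2|\nabla\sqrt\rho|^2+r^{-2})$.
\end{proof}

The next lemma takes the place of a neck analysis. It combines the classical zero curvature form of Liouville's equation with the bound of holonomy by curvature, for which see \cite{CVS}.

\begin{lemma}\label{holonomy}
An admissible pair on $\overline{B_r}$ satisfies $\big|\sin\big(\frac18\int_{B_r}\rho\big)\big|\le C\big(r\gamma+\int_{\partial B_r}\sqrt\rho\big)$.
\end{lemma}

\begin{proof}
By approximation we may take the pair smooth. Let $\mathbf i,\mathbf j,\mathbf k$ be the quaternion units, $b=\sqrt{\rho/8}$ and $w=\log\rho-v$. The connection $d+A$ with
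$A_1=b\,\mathbf i-\frac14\partial_2v\,\mathbf k$ and $A_2=b\,\mathbf j+\frac14\partial_1v\,\mathbf k$ has curvature
\[
F=\partial_1A_2-\partial_2A_1+[A_1,A_2]=-\tfrac14f\,\mathbf k+\tfrac b2(\partial_1w\,\mathbf j-\partial_2w\,\mathbf i),
\]
so $\int|F|\le Cr\gamma$. In polar coordinates $(s,\theta)$ let $q$ solve $(\partial_s+A_s)q=0$ with $q=1$ at the origin. Then $|q|=1$ and $(\partial_s+A_s)(\partial_\theta+A_\theta)q=sFq$. Hence $\int_0^{2\pi}|(\partial_\theta+A_\theta)q|\,d\theta\le\int|F|$ at $s=r$. On this circle $A_\theta$ equals $\frac r4\partial_sv\,\mathbf k$ plus a term of modulus $rb$. Therefore the path $\exp(\frac r4\mathbf k\int_0^\theta\partial_sv)\,q(r,\theta)$ has length at most $\int|F|+\int_{\partial B_r}b$. The distance between its endpoints is $2|\sin(\frac18\int_{B_r}\Delta v)|$, and $|\int_{B_r}f|\le Cr\gamma$.
\end{proof}

\begin{prop}\label{atoms}
If $D(t_n)\le C$ and $u(t_n)\to0$ in measure, then a subsequence of $u(t_n)$ converges weakly to a finite sum of atoms with masses in $8\pi\N$.
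\end{prop}

\begin{proof}
Let $\mu$ be a weak limit. Near a point with $\mu(\{x\})<m_0$, Lemma \ref{small} bounds $u(t_n)$ in $L^2$, so $u(t_n)\to0$ in $L^1$ there. Thus $\mu$ is a finite sum of atoms. Centre a chart at an atom of mass $m$. For small $r$ there are $r_n\in(r,2r)$ with $\int_{\partial B_{r_n}}\sqrt{u(t_n)}\to0$, and Lemma \ref{holonomy} gives $|\sin(m/8)|\le Cr$.
\end{proof}

We will use the symmetrization identity
\begin{equation}\label{sym}
\int X\cdot\nabla(\Gamma*\mu)\,d\mu=-\frac1{4\pi}\iint k_X\,d\mu\,d\mu,\qquad k_X(x,y)=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.
\end{equation}

\begin{lemma}\label{virial}
At any time, every ball of radius $r$ has mass at most $8\pi+C(1+\sqrt{\D S})\,r^{2/3}$.
\end{lemma}

\begin{proof}
Let $A=1+\sqrt{\D S}$. It suffices to bound $m(r)=\int_{B_r}\rho$ in a chart, for $r\le1$. Let $X_0=x\min\{1,r/|x|\}$ and $X=\chi X_0$, where $\chi$ is a cutoff between $B_1$ and $B_2$. The field $X_0$ is monotone and $X-X_0$ is $Cr$-Lipschitz, so $k_X\ge\one_{B_r\times B_r}-Cr$.

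Write $v=\Gamma*(\rho\one_{B_4})+v_1+v_2$ with $v_1=-\tau\Gamma*(\omega v_t\one_{B_4})$. By elliptic estimates and Lemma \ref{weak}, $\|\nabla v_1\|_{H^1(B_4)}\le C\sqrt\D$ and $|\nabla v_2|\le C\sqrt D$ in $B_2$. Since $|X|\le r$, \eqref{basic} gives
\[
\Big|\int\rho X\cdot\nabla(v_1+v_2)\Big|+\Big|\int(\nabla\rho-\rho\nabla v)\cdot X\Big|\le CAr .
\]
Set $\phi(r)=\int_{B_4}\rho\min\{1,r/|x|\}$. Then $\phi=m+r\phi'$ and $\int_{B_4}\rho\dv X_0=2m+r\phi'$, so \eqref{sym} yields
\[
2(m-8\pi)\le\frac{m^2}{4\pi}-2m\le r\phi'+CAr .
\]
Thus $\phi-8\pi\le\frac32r\phi'+CAr$, that is, $(r^{-2/3}(\phi-8\pi))'\ge-CAr^{-2/3}$. Integrate over $(r,1)$.
\end{proof}

\begin{prop}\label{energy}
At any time, $-\F\le C\log S$ and $S\le CD/\min u$.
\end{prop}

\begin{proof}
Minimizing in $v$ and using $G_0\le\frac1{2\pi}\log\frac1d+C$, we get for small $r$
\[
\F\ge\int u\log u-\frac I{4\pi}-C\log\frac1r,\qquad I=\iint_{d(x,y)<r^2}u(x)u(y)\log\frac1{d(x,y)} .
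\]
The logarithmic Hardy--Littlewood--Sobolev inequality \cite{CL} states that
$\iint\rho(x)\rho(y)\log\frac1{|x-y|}\le\frac m2\int\rho\log\frac\rho m+Cm^2$ for densities of mass $m$ on $\R^2$. On a geodesic ball $B$ of radius $r$ and mass $m_B$ it gives
\[
\iint_{B\times B}u(x)u(y)\log\frac1{d(x,y)}\le\frac{m_B}2\int_Bu\log(2+u)+Cm_B .
\]
Integrate with respect to the centre of $B$. Balls have area $\pi r^2(1+O(r))$, and so does the intersection of two of them whose centres are $r^2$-close. Hence
\begin{equation}\label{HLS}
I\le(1+Cr)\,\frac{\sup_Bm_B}2\int_Mu\log(2+u)+C .
\end{equation}
For $r=cS^{-3}$, Lemma \ref{virial} gives $m_B\le8\pi+C/S$. By \eqref{basic}, $I\le4\pi\int u\log u+C$, which proves the first claim.

For the second, let $w=\log u-v$. Then $\|\nabla w\|_2^2\le\D/\min u$ and $\bar w\ge-1/\min u$. Therefore
\[
\tfrac12\|\nabla v\|_2^2\le\F-\int\beta v-\lambda\bar w-\int u(w-\bar w)\le C+\frac\lambda{\min u}+C\Big(\frac{S\D}{\min u}\Big)^{1/2},
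\]
and Young's inequality concludes, since $\min u\le C$.
\end{proof}

\section{Isolation of concentration profiles}\label{secprofile}

The standard bubble, of mass $8\pi$, and its potential are
\[
U_{\eps,\xi}=\frac{8\eps^2}{(\eps^2+|x-\xi|^2)^2},\qquad V_{\eps,\xi}=\Gamma*U_{\eps,\xi}=-2\log(\eps^2+|x-\xi|^2).
\]
We need to approximate by bubbles with a polynomial rate, which a compactness argument does not provide. Instead we perturb the classical fact that $v_{zz}-\frac12v_z^2$ is holomorphic for solutions of Liouville's equation (see e.g.\ \cite{CW}).

\begin{prop}\label{bubble}
There are $\alpha\in(0,\frac12]$, $p>1$ and $r_*>0$ with the following property. Let $(\rho,v)$ be admissible on $B_{20}$, with $\gamma\le1$, $\int_{B_{20}}\rho\le8\pi+m_0/2$ and $\int_{B_{r_0}}\rho\ge m_0$ for some $r_0\le r_*$. Then there is $U=U_{\eps,\xi}$, with $\eps\le Cr_0$ and $|\xi|\le C\sqrt{r_0}$, such that
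\begin{gather}
\int_{B_s(\xi)}|\rho-U|\le C(\eps^\alpha+s^2\gamma^2)\quad\text{for all }s\le5,\label{L1}\\
\|\rho-U\|_{L^p(B_5(\xi))}\le C(\eps^\alpha+\gamma).\label{Lp}
\end{gather}
\end{prop}

\begin{proof}
\emph{Choice of the scale.} Start from $B_{r_0}$. Whenever a disc of radius $r/2$ centred within $\sqrt r$ of the centre of the current disc $B_r(x)$ has mass at least $m_0$, pass to it. This process stops, and the centre moves by at most $C\sqrt{r_0}$. Translate the final disc to $B_r$. By Lemma \ref{small} and a covering,
\begin{equation}\label{core}
\int_{B_s(y)}(\rho^2+|\nabla\sqrt\rho|^2)\le Cs^2r^{-4}\qquad\text{if }s\ge r,\ B_s(y)\subset B_{\sqrt r}.
\end{equation}
Elliptic estimates and \eqref{logint} give $\int_{B_{\sqrt r/2}}|\nabla v|^2\le C|\log r|$. Let $R=r^{0.99}$. Represent $v$ in $B_{4R}$ as the potential of $\rho+f$ plus a harmonic function, whose oscillation on $B_{2R}$ is bounded. Since the mass is less than $9\pi$, \eqref{core} with $s=r$ yields
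\begin{equation}\label{osc}
\operatorname{osc}_{B_{2R}}v\le\tfrac92\log(R/r)+C .
\end{equation}

\emph{The core.} In the sense of distributions, $\Theta=v_{zz}-\frac12v_z^2$ satisfies
\[
4\,\partial_{\bar z}\Theta=-(\rho_z-\rho v_z)+v_zf-f_z .
\]
On $B_{\sqrt r/2}$ the first two terms have $L^1$ norm at most $C|\log r|$, and $\|f\|_2\le1$. Using the Cauchy and Beurling transforms, we write $\Theta=\Theta_1+\Theta_2$ there, with $\|\Theta_1\|_{L^{2,\infty}}\le C|\log r|$ and $\Theta_2$ holomorphic. Testing with radial mollifiers of radius $\sqrt r/4$ gives $|\Theta_2|\le C|\log r|/r$ on $B_{\sqrt r/4}$. Hence
\[
\|R^2\Theta(R\,\cdot)\|_{L^{3/2}(B_2)}\le C(R+R^2/r)|\log r|\le Cr^{0.98}|\log r| .
\]
For any real function $\varphi$ on $B_2$ there is $P=A|x|^2+b\cdot x+c$ with $\|\varphi-P\|_{\infty}\le C\|\varphi_{zz}\|_{3/2}$. Indeed, all third derivatives of $\varphi$ are combinations of derivatives of $\varphi_{zz}$ and its conjugate. By Ne\v cas' inequality $\|\phi-\bar\phi\|_{3/2}\le C\|\nabla\phi\|_{W^{-1,3/2}}$, the Hessian is then within $C\|\varphi_{zz}\|_{3/2}$ of a constant matrix, whose trace-free part obeys the same bound.

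We apply this at scale $R$ to $\varphi=e^{-v/2}$, for which $\varphi_{zz}=-\frac12\Theta\varphi$. By \eqref{osc}, $\max\varphi/\min\varphi\le Cr^{-0.03}$ on $B_{2R}$. So for small $r$ we have $P>0$ and
\[
|v+2\log P|\le r^{0.9}\quad\text{in }B_R .
\]
Set $U=2\Delta\log P=2(4Ac-|b|^2)/P^2$, so that
\begin{equation}\label{diff}
\rho-U=-\Delta(v+2\log P)-f .
\end{equation}
Testing with cutoffs at scale $r$ gives $\int_{B_{2r}}U\ge m_0/2$. This forces $U=U_{\eps,\xi}$ with $\eps+|\xi|\le Cr$. Likewise $\int_{B_{r/4}(\xi)}U\le2m_0$, so $\eps\ge r/4$. By \eqref{core}, $\|\nabla(\rho-U)\|_{L^1(B_R)}\le CRr^{-2}$. Mollifying \eqref{diff} at scale $\varsigma=r^{1.1}$ we obtain
\begin{equation}\label{coreL1}
\int_{B_{R/2}}|\rho-U|\le C\big(\varsigma Rr^{-2}+r^{0.9}R^2\varsigma^{-2}+R\big)\le Cr^{0.09}.
\end{equation}

\emph{The neck.} Move the origin to $\xi$. By \eqref{coreL1} and the bound on the total mass, for a fixed large $C_1$ the mass inside $B_{C_1\eps}$ exceeds $6\pi$ and the mass outside is less than $m_0$. Let $A_s=B_{2s}\setminus B_s$ with $2C_1\eps\le s\le5$, and let $\bar v(s)$ be the mean of $v$ on $\partial B_s$. Lemma \ref{small} gives $\|\rho\|_2\le C/s$ on a slightly larger annulus, so $|v-\bar v(s)|\le C$ on $A_s$. Moreover $-2\pi s\bar v'(s)\ge6\pi-Cs$, so $\bar v(Qs)\le\bar v(s)-3\log Q+C$ for $Q>1$, $Qs\le5$.

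The function $z=\sqrt\rho\,e^{-v/2}$ satisfies $4\int e^v|\nabla z|^2\le\gamma^2$. By Poincar\'e's inequality,
\[
(Qs)^{-1}\|z\|_{L^2(A_{Qs})}\le s^{-1}\|z\|_{L^2(A_s)}+C_Q\|\nabla z\|_{L^2(B_{2Qs}\setminus B_s)} .
\]
For $y(s)=(\int_{A_s}\rho)^{1/2}$ this means $y(Qs)\le CQ^{-1/2}y(s)+C_Qs\gamma$. Fixing $Q$ large and iterating, we get $\int_{A_s}\rho\le C(\eps/s)^c+Cs^2\gamma^2$. Summing over dyadic annuli outside $B_{R/4}$ and using \eqref{coreL1} proves \eqref{L1}.

Finally, $\rho-U$ has $L^2$ norm at most $C/s$ on $A_s$ and at most $C/\eps$ on $B_{2C_1\eps}$. Interpolate with \eqref{L1} on each of these sets and sum. For $p$ close to $1$, and after halving $\alpha$, we obtain \eqref{Lp}.
\end{proof}

\begin{lemma}\label{expansion}
Let $M$ be closed. Suppose $\D(t_n)\to0$ and $u(t_n)\rightharpoonup8\pi\sum_{j=1}^k\delta_{x_j}$ with distinct $x_j$. Then $\F(t_n)\to\HH_k(x_1,\dots,x_k)$. If also $\D(t_n)S(t_n)\to0$, then $\{x_1,\dots,x_k\}$ is critical for $\HH_k$.
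\end{lemma}

\begin{proof}
Since $v=G_a(u-\beta)-\tau G_av_t$, we have $\F=\int u\log u-\frac12\int(u-\beta)G_a(u-\beta)+O(\D)$. Apply Proposition \ref{bubble}, rescaled, on small fixed discs around the $x_j$. The differences $\omega u-U_j$ are bounded in $L^p$ and tend to zero in $L^1$, by \eqref{L1} and the weak convergence. Outside the discs $u$ is bounded in $L^2$ and tends to zero in $L^1$. So $u$ is a sum of bubbles plus an error which vanishes in $L^q$ for some $q>1$. This error does not affect the limit of $\F$, because $G_a$ maps $L^q$ to $L^\infty$ and $\log(2+U_j)$ is bounded in $L^{q'}$.

In a chart $G_a=\Gamma(x-y)+\tilde R(x,y)$, where $\tilde R$ is $C^1$ and $\tilde R(x,x)=R_a-\frac1{4\pi}\log\omega$. The entropy of $U_j/\omega$ is $\int U_j\log U_j-8\pi\log\omega(x_j)+o(1)$, so the terms with $\log\omega$ cancel. The first claim now follows from $\int U\log U-\frac12\int UV=8\pi(\log8-1)$.

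For the second, let $X$ be a vector field which is constant in a chart near $x_j$ and vanishes near the other points. Then $\int(\nabla u-u\nabla v)\cdot X\to0$, and $|\int uX\cdot\nabla G_av_t|\le C\sqrt{\D S}\to0$ by \eqref{basic}. Hence
\[
-\int u\dv X-\frac12\iint\big(X(x)\cdot\nabla_x+X(y)\cdot\nabla_y\big)G_a\;u(x)u(y)+\int uX\cdot\nabla G_a\beta\to0 .
\]
The kernel is bounded, and continuous near each $(x_i,x_l)$. As $\dv X=X\cdot\nabla\log\omega$ near $x_j$, the limit of the left side is $X\cdot\nabla_{x_j}\HH_k$.
\end{proof}

\section{Lower bounds on the density}\label{secpos}

The first lemma adapts Moser's logarithmic estimate \cite{Mos}. It is essential that its right side is sublinear in $D$.

\begin{lemma}\label{positivity}
Let $\Omega=B_R$ and $\Omega'=B_{R/2}$ be coordinate discs with $R\le1$, or let $\Omega=\Omega'=M$ and $R=1$. Let $t_1<t_2\le t_1+2R^2$, and suppose that $u\ge\kappa$ on a subset of $\Omega\times(t_1,t_2)$ of measure at least $\nu R^4$. Then
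\[
\frac1{R^2}\int_{\Omega'}\log_+\frac\kappa{u(t_2)}\le C\Big(\frac1\nu+\frac1R\int_{t_1}^{t_2}\sqrt D\Big).
\]
\end{lemma}

\begin{proof}
Let $\zeta=(1-|x|^2/R^2)_+$ in the first case and $\zeta=1$ in the second. Put $\ell=\log_+(\kappa/u)$, let $\bar\ell$ be its mean on $\Omega$, and let $N=\|\zeta\nabla\ell\|_2$. The weighted Poincar\'e inequality \cite{BS} states that $\|\ell-\bar\ell\|_{L^2(\Omega)}\le CRN$. In particular $\zeta(\ell-\bar\ell)$ and $\psi=\zeta^2(\ell-\bar\ell)$ have gradients of $L^2$ norm at most $CN$.

Let $\Psi(u)=\ell-(1-u/\kappa)_+$, so that $\Psi\ge0$, $|u\Psi'|\le1$ and $\Psi''=u^{-2}\one_{u<\kappa}$. By Lemma \ref{weak},
\[
\frac d{dt}\int\zeta^2\Psi(u)\le-N^2-\int\zeta^2\nabla\ell\cdot\nabla v+CN+C .
\]
Furthermore
\[
-\int\zeta^2\nabla\ell\cdot\nabla v=-\int\psi u-\int\psi f+\int(\ell-\bar\ell)\nabla\zeta^2\cdot\nabla v .
\]
The first term is at most $C\bar\ell$, because $\ell\ge0$. The third is at most $CR^{-1}\|\zeta(\ell-\bar\ell)\|_3\|\nabla v\|_{L^{3/2}(\Omega)}\le CN$. For the second, let $\psi_\eta$ be a mollification of $\psi$ at scale $\eta R$, with $\eta\le1$. Then $\|\psi-\psi_\eta\|_2\le C\eta RN$ and $|\psi_\eta|+R|\nabla\psi_\eta|\le CN/\eta$. Since $\int\psi_\eta f=\int\nabla\psi_\eta\cdot\nabla v-\int\psi_\eta u$, we get $|\int\psi f|\le CN(\eta R\sqrt D+1/\eta)$. Choosing $\eta=(1+R\sqrt D)^{-1/2}$,
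\[
\frac d{dt}\int\zeta^2\Psi(u)\le-\tfrac12N^2+C\bar\ell+C(1+R\sqrt D).
\]
Let $s=(t-t_1)/R^2$, $y=R^{-2}\int\zeta^2\Psi(u)$ and $\nu(s)=R^{-2}|\{u\ge\kappa\}\cap\Omega|$. We have $cy\le\bar\ell\le C(y+1+N)$ and $\nu(s)\bar\ell^2\le CN^2$. Hence $y'\le-c\nu(s)y^2+Cy+b$, with $b=C(1+R\sqrt D)$. The function $z=e^{-Cs}y-\int_0^sb$ satisfies $z'\le-c\nu(s)z_+^2$. As $\int\nu(s)\,ds\ge\nu$, at the final time $z\le C/\nu$.
\end{proof}

By Chebyshev's inequality, the conclusion of the lemma reproduces its hypothesis with a smaller $\kappa$, so the lemma can be iterated. If $u\ge\kappa$ on a subset of $M\times(t_1,t_1+1)$ of measure $\nu$, iteration over unit time intervals gives
\begin{equation}\label{Lbound}
L(t)\le C\Big(\log_+\frac1\kappa+\frac1\nu+\int_{t_1}^t\sqrt D\Big)\qquad\text{for all }t\ge t_1+1 .
\end{equation}
To reach a pointwise bound we use the following estimate, proved in the Appendix.

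\begin{lemma}\label{moser}
Let $R\le1$ and $\int_{t-R^2}^tD\le1$. If $\psi\ge0$ is a continuous weak subsolution of $\psi_t=\Delta\psi-\nabla v\cdot\nabla\psi$ on $M\times[t-R^2,t]$, then $\sup_s\|\psi(s)\|_2\le C\|\psi(t-R^2)\|_2$, and in each chart
$\psi(0,t)\le CR^{-4}\int_{t-R^2}^t\int_{B_R}\psi$.
\end{lemma}

\begin{prop}\label{minu}
Let $t\ge1$ and $K\ge2$, and suppose $\int_{t-\sigma}^tD\le K\sigma$ for all $\sigma\in(0,1]$. Then
\[
\log\frac1{\min u(t)}\le C\bigg(\sup_{[t-1,t]}L+\log K+\Big(\log K\int_{t-1}^tD\Big)^{1/2}\bigg).
\]
\end{prop}

\begin{proof}
Centre a chart at a minimum point of $u(t)$. Let $R_j=2^{-j}$, and let $J$ be the first index with $KR_J^2\le1$. Define
\[
\kappa_0=\exp\Big(-C\sup_{[t-1,t]}L\Big),\qquad\kappa_{j+1}=\kappa_je^{-Cl_j},\qquad l_j=1+R_j^{-1}\int_{t-R_j^2}^t\sqrt D .
\]
By induction, Lemma \ref{positivity} shows that $u\ge\kappa_j$ on half of $B_{R_j}$ at each time in $[t-R_j^2,t]$. By Cauchy--Schwarz,
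\[
\sum_{j\le J}l_j\le J+1+C\int_{t-1}^t\Big(\frac{D(s)}{R_J^2+t-s}\Big)^{1/2}ds\le C\log K+C\Big(\log K\int_{t-1}^tD\Big)^{1/2}.
\]
It remains to prove that $\ell=\log(\kappa_J/u)$ satisfies $\ell(0,t)\le C$.

Let $R=R_{J+1}$. As $l_J\le2$, the lemma bounds the mean of $\ell_+$ over $B_R$ at all times in $[t-R^2,t]$. Also
\[
\ell_t=\Delta\ell-|\nabla\ell|^2-\nabla v\cdot\nabla\ell-u-f\le\Delta\ell-\nabla v\cdot\nabla\ell-f .
\]
Let $\vartheta$ solve $\vartheta_t=\Delta\vartheta-\nabla v\cdot\nabla\vartheta-f$ on $M$ with $\vartheta(t-R^2)=0$. By Lemma \ref{moser}, on this interval the homogeneous propagator is bounded on $L^2$, and its norm from $L^2$ at time $s$ to $L^\infty$ at time $t$ is at most $C(t-s)^{-1/2}$. Duhamel's formula gives $\|\vartheta(s)\|_2\le CR$ and
\[
\|\vartheta(t)\|_\infty\le C\int_{t-R^2}^t\Big(\frac{D(s)}{t-s}\Big)^{1/2}ds\le CR\sqrt K\le C,
\]
where the integral is estimated on dyadic intervals. Now apply Lemma \ref{moser} to $(\ell-\vartheta)_+$.
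\end{proof}

We define the set of \emph{typical times}
\[
\T_K=\Big\{t\ge2:\ \int_{t-\sigma}^{t+\sigma}D\le K\sigma\ \text{ for all }\sigma\in(0,1]\Big\}.
\]
By the Hardy--Littlewood maximal inequality, $|[t_1,t_2]\setminus\T_K|\le\frac CK\int_{t_1-1}^{t_2+1}D$ for $t_1\ge2$. For $t\in\T_K$ we have $D(t)\le K$ and
\begin{equation}\label{typical}
\log\frac1{\min u(t)}\le C_K\Big(1+\sup_{[t-1,t]}L\Big).
\end{equation}

\section{Global quantization and proof of Theorem \ref{domain}}\label{secquant}

We need a regularity criterion of a familiar kind (cf.\ \cite{NSS}). A proof is in the Appendix.

\begin{lemma}\label{epsreg}
There is $m_1>0$ such that, if $r\le1$ and all balls of radius $r$ have mass at most $m_1$ during $[t-r^2,t]$, then $u(t)\le Cr^{-2}$.
\end{lemma}

\step{Step 1}{For $t\ge1$ one has $\int_0^tD\le Ct$ and $L(t)\le Ct$.}

\begin{proof}
Let $E(t)=2+\int_0^tD$. By \eqref{Lbound}, $L(t)\le C\sqrt{tE(t)}$. The function $D/E^2$ is integrable on $(0,\infty)$. So, by the maximal inequality, all $t\ge2$ outside a set of finite measure satisfy the hypothesis of Proposition \ref{minu} with $K=E(t)^2$. For these $t$, Propositions \ref{energy} and \ref{minu} give
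\[
E(t)=2+2t+\F(0)-\F(t)\le C\big(t+\log E+\sqrt{tE}+\sqrt{E\log E}\big),
\]
whence $E(t)\le Ct$. Since $E$ is increasing, this extends to all $t\ge1$.
\end{proof}

\step{Step 2}{Suppose that $t_n\to\infty$, $\int_{t_n-1}^{t_n+3}\D\le C$, and $u(\cdot,t_n+\cdot)$ does not tend to zero in measure on $M\times(-1,0)$. Then the solution converges to an equilibrium.}

\begin{proof}
Along a subsequence, \eqref{Lbound} gives $L\le C$ on $[t_n,t_n+2]$. For a fixed large $K$ choose $t_n'\in\T_K\cap[t_n+1,t_n+2]$. By \eqref{typical} and Proposition \ref{energy}, $S(t_n')\le C$ and $\F(t_n')\ge-C$. Thus $\F_\infty$ is finite and $\int_0^\infty\D<\infty$.

By \eqref{basic} the functions $u(t_n')$ are equi-integrable. By \eqref{speed} there are then $r,l_0>0$ such that balls of radius $r$ have mass at most $m_1$ as long as
\begin{equation}\label{trap}
\int_{t_n'}^t\sqrt\D\le l_0 .
\end{equation}
For such $t\ge t_n'+2$, Lemma \ref{epsreg} and parabolic regularity bound the solution in every $C^m$ on the original surface. Pick $t_n''\in[t_n'+2,t_n'+3]$ with $\D(t_n'')\to0$. A subsequence of $(u,v)(t_n'')$ tends to an equilibrium $(u_*,v_*)$ of energy $\F_\infty$.

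We finish as in \cite{Sim,FLP}. The functional $J_\lambda$ is analytic on the functions of zero mean in $H^1$, and its Hessian is Fredholm. The \L ojasiewicz--Simon inequality \cite{FM} then gives $\vartheta\in(0,\frac12]$ with $|J_\lambda(v)-J_\lambda(v_*)|^{1-\vartheta}\le C\|J_\lambda'(v)\|_{H^{-1}}$ near $v_*$. Since $\|v_t\|_2\le C\sqrt\D$, for small $l_0$ and large $n$ this applies to $v(t)$ for all $t\ge t_n''$ satisfying \eqref{trap}.

Let $\pi_v=\lambda e^v/\int e^v$. Poincar\'e's inequality for $ue^{-v}$ gives $\|u-\pi_v\|_2^2\le C\D$. Moreover
\[
J_\lambda'(v)=u-\pi_v-\tau v_t,\qquad\F-J_\lambda(v)-\lambda\log\lambda=\int u\log\frac u{\pi_v}\le C\|u-\pi_v\|_2^2 .
\]
So $(\F-\F_\infty)^{1-\vartheta}\le C\sqrt\D$, which implies $\int_{t_n''}^t\sqrt\D\le C(\F(t_n'')-\F_\infty)^\vartheta$. For large $n$, \eqref{trap} therefore holds forever. Hence $v(t)$ converges in $L^2$, $u(t)$ converges weakly, and the $C^m$ bounds give smooth convergence.
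\end{proof}

\step{Step 3}{Suppose that the solution does not converge to an equilibrium, that $t_n\to\infty$ and that $\int_{t_n-1}^{t_n+3}\D\le C$. Then there are $t_n'\in(t_n-1,t_n)$ such that a subsequence of $u(t_n')$ tends to a finite sum of atoms with masses in $8\pi\N$. If the integrals tend to zero, the same is true of $u(t_n)$.}

\begin{proof}
By Step 2 we can choose $t_n'$ with $D(t_n')\le C$ and $u(t_n')\to0$ in measure. Apply Proposition \ref{atoms}, and \eqref{speed} for the last assertion.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{domain}]
Step 1 provides a sequence $t_n$ as in Step 3. An atom of the double which lies on $\partial M$ leaves half of its mass in $M$.
\end{proof}

\section{The width of a bubble}\label{secwidth}

From now on $M$ is a smooth closed surface. Since $\|\nabla v\|_2^2$ is of order $\log(1/\eps)$ for a bubble of width $\eps$, the next result says that bubbles are at least as wide as a power of $\min u$.

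\begin{prop}\label{width}
For all $t_1\in\T_K$ one has $S(t_1)\le C_K\log\big(2+1/\min u(t_1)\big)$.
\end{prop}

The proof uses a local moment, as in blow-up criteria for the case $\tau=0$ (e.g.\ \cite{BKZ}). Here $\tau v_t$ creates an extra term, whose direct estimate is far larger than the effect we have to detect. We show that it is, up to higher order, a time derivative with a favourable sign.

\begin{proof}
Let $\kappa=\min\{\frac12,\min u(t_1)\}$, $\theta=\alpha/10$, $N=1+8/\alpha$ and $\delta=c_0\kappa^{2/\theta}$, with $c_0$ small. Constants may depend on $K$, but not on $c_0$ or $\kappa$.

If every coordinate disc $B_{\delta^N}$ has mass less than $m_0$ at time $t_1$, then Lemma \ref{small} bounds $\|u\|_2$, and so $\|\nabla v\|_4$, by a power of $1/\delta$. The claim then follows from \eqref{logint}. So we assume that one of these discs has mass at least $m_0$. We will deduce $\kappa\le C\delta^{\theta/2}$, which is false for small $c_0$.

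\step{Step 1}{Rescaling.} Proposition \ref{energy} gives $S(t_1)\le C/\kappa$. By Lemma \ref{virial}, discs of radius $20\delta^\theta$ have mass at most $8\pi+m_0/2$. Proposition \ref{bubble}, applied at scale $\delta^\theta$, yields a point whose geodesic balls of radius $r$ have mass $8\pi+O(r^2)$ for $c\delta^4\le r\le c\delta^\theta$.

Take isothermal coordinates at this point with $\omega=1+O(|x|^2)$. Rescale space by $\delta$, write $t=t_1+\delta^2s$, and call $(\rho,v)$ the resulting pairs, for $s\in[0,1]$. Put $\gamma(s)=\delta\sqrt{D}$ and $R=c\delta^{\theta-1}$. The defects and $\|v_s\|_2$ are at most $C\gamma$, and
\begin{equation}\label{initial}
\int_0^1\gamma^2\le C\delta^2,\qquad\Big|\int_{B_r}\rho(0)-8\pi\Big|\le C\delta^2r^2\quad(\delta^3\le r\le4R),\qquad\rho(0)\ge c\kappa\delta^2 .
\end{equation}
We have $\rho_s=\dv j$ with $\int|j|^2/\rho\le C\gamma^2$. On $B_4$ one has $|\omega-1|+|\nabla\omega|\le C\delta^2$. Since $v$ is bounded in $L^4(M)$, it follows that when $\gamma\le1$,
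\begin{equation}\label{flat}
\int_{B_4}\frac{|j-\nabla\rho+\rho\nabla v|^2}\rho\le C\delta^4,\qquad\|f+\tau v_s\|_{L^2(B_4)}\le C\delta^{3/2}.
\end{equation}

For compactly supported Lipschitz $\psi$ we have $|\frac d{ds}(\int\psi^2\rho)^{1/2}|\le C\gamma\|\nabla\psi\|_\infty$. So for all $s\in[0,1]$ and $1\le r\le R$,
\begin{equation}\label{moments}
\int_{B_{20}}|x|^2\rho\le C\delta^2,\qquad\int_{B_{2r}\setminus B_r}\rho\le C\delta^2r^2 .
\end{equation}
Fix a cutoff $\chi$ between $B_1$ and $B_3$. Then $|\frac d{ds}\int\chi\rho|\le C\delta\gamma$, so the measure $\mu=\rho\one_{B_4}dx$ has mass $m=8\pi+O(\delta^2)$. Define
\[
\xi(s)=\frac1{8\pi}\int x\chi\rho,\qquad\eps(s)=\delta^2+\frac1{4\pi^2}\int|x-\xi|\chi\rho .
\]
These satisfy
\begin{equation}\label{param}
|\xi|+\eps\le C\delta,\qquad|\dot\xi|+|\dot\eps|\le C\gamma,\qquad|\xi(0)|+\eps(0)+\Big|\int(x-\xi)\,d\mu\Big|\le C\delta^2 .
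\end{equation}

\step{Step 2}{Good times.} Call $s$ \emph{good} if $\gamma(s)\le\delta^{1-\theta}$. The other times form a set of measure at most $C\delta^{2\theta}$, on which $\int\gamma\le C\delta^{1+\theta}$.

At a good time, Proposition \ref{bubble} gives $U_*=U_{\eps_*,\xi_*}$ with $\eps_*\le C\delta$ and $\|\rho-U_*\|_{L^p(B_4)}\le C\delta^\alpha$. By \eqref{moments}, $|\xi_*|\le C\delta$ and $\int_{B_4}(\rho+U_*)|x-\xi_*|^2\le C\delta^2|\log\delta|$. By H\"older's inequality, for any $\phi$,
\begin{equation}\label{holder}
\int_{B_4}|\rho-U_*|\,|x-\xi_*|\,|\phi|\le C\delta^{1+\alpha/3}\|\phi\|_{2p'} .
\end{equation}
Taking $\phi=1$ and using $\int|x-\xi_*|U_*=4\pi^2\eps_*$, we obtain
\begin{equation}\label{close}
|\xi-\xi_*|+|\eps-\eps_*|\le C\delta^{1+\alpha/3}.
\end{equation}

Let $\eta=v-\Gamma*\mu$, so that $-\Delta\eta=f$ in $B_4$. It is the sum of three terms: $\Gamma*(f\one_{B_R})$, $\Gamma*(\rho\one_{B_R\setminus B_4})$, and a function $h$ harmonic in $B_R$ with $\int_{B_R}|\nabla h|\le CR(1+R\gamma)$. Their gradients are bounded in $H^1(B_3)$ by $C\gamma\sqrt{\log R}$, $C\delta^2R$ and $C(R^{-1}+\gamma)$ respectively. So at good times
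\begin{equation}\label{eta}
\|\nabla\eta\|_{H^1(B_3)}\le C\delta^{1-2\theta}.
\end{equation}

\step{Step 3}{A monotonicity formula.} Let $\Phi(q)=4-q$ for $q\le3$ and $\Phi(q)=\frac14(5-q)_+^2$ for $q\ge3$. This function is $C^{1,1}$ and satisfies
\begin{equation}\label{Phi}
4q\Phi''+(q-4)\Phi'-\Phi\ge0 .
\end{equation}
For $0\le s\le s_1:=1-\delta^\theta$ put $\sigma=1-s$, $\varphi(x,s)=\sigma\Phi(|x|^2/\sigma)$ and
\[
Y(s)=\int\varphi(x-\xi(s),s)\,\rho\,dx-32\pi\sigma .
\]
Let also $\Lambda=\Lambda_{\eps,\xi}=4\eps^2/(\eps^2+|x-\xi|^2)$. It satisfies $\nabla\Lambda=-(x-\xi)U_{\eps,\xi}$ and $\|\Lambda\|_2\le C\eps$, and its derivatives in $\eps$ and $\xi$ are bounded in $L^2$. We claim that
\begin{equation}\label{mono}
Y(s_1)-Y(0)\ge-2\tau\int_0^{s_1}\!\!\int\chi\Lambda v_s-C\delta^{2+\theta}.
\end{equation}

With $\varphi$ centred at $\xi$,
\[
Y'=32\pi+\int\varphi_s\rho-\int j\cdot\nabla\varphi-\dot\xi\cdot\int\rho\nabla\varphi .
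\]
For $|x-\xi|^2\le3\sigma$ we have $\varphi_s=-4$ and $\nabla\varphi=-2(x-\xi)$. So by \eqref{moments} and \eqref{param} the last term is $O(\gamma\delta^2\sigma^{-1/2})$, and $|Y'|+|\int\chi\Lambda v_s|\le C(\delta^2/\sigma+\delta\gamma)$. The times which are not good thus contribute $O(\delta^{2+\theta})$ to \eqref{mono}.

Fix a good time. In the first two integrals we recentre $\varphi$ at $\xi_*$ and replace $j$ by $\nabla\rho-\rho\nabla v$. By \eqref{close}, \eqref{flat} and \eqref{moments} this costs $O(\delta^{1+\alpha/3}\gamma+\delta^3\sigma^{-3/2})$. Taking $\xi_*$ as the origin,
\begin{equation}\label{Yprime}
Y'\ge32\pi+\int(\varphi_s+\Delta\varphi)\,d\mu+\int\nabla\varphi\cdot\nabla(\Gamma*\mu)\,d\mu+\int\rho\nabla\varphi\cdot\nabla\eta-C\delta^{2+\theta}.
\end{equation}
Write $\nabla\varphi=-2x+Z$, where $Z=b(x)x$ and $b=2+2\Phi'$ vanishes for $|x|^2\le3\sigma$. Then
\[
|k_Z(x,y)-b(x)-b(y)|\le C\sigma^{-3/2}|x||y|(|x|+|y|).
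\]
Indeed, the left side is always bounded, it vanishes if $|x|^2,|y|^2\le3\sigma$, and it is $O(|y|/|x|)$ if $|x|^2>3\sigma\ge3|y|^2$. By \eqref{sym} and \eqref{moments}, up to errors $O(\delta^3\sigma^{-3/2})$,
\[
\int\nabla\varphi\cdot\nabla(\Gamma*\mu)\,d\mu=\frac{m^2}{2\pi}-\frac m{2\pi}\int b\,d\mu=\frac{m^2}{2\pi}-8m-8\int\Phi'd\mu\ge-32\pi-8\int\Phi'd\mu .
\]
Here we used $m=8\pi+O(\delta^2)$ and $\int b\,d\mu\le C\delta^2/\sigma$. Since $\varphi_s+\Delta\varphi=4q\Phi''+(q+4)\Phi'-\Phi$, inequality \eqref{Phi} shows that the first three terms in \eqref{Yprime} add up to at least $-C\delta^{2+\theta}$.

In the fourth term we replace $\rho$ by $U_*$, at a cost $C\delta^{2+\alpha/3-2\theta}$ by \eqref{holder} and \eqref{eta}. Let $\Lambda_*=\Lambda_{\eps_*,\xi_*}$. The field $U_*\nabla\varphi-2\nabla(\chi\Lambda_*)$ vanishes within $\sqrt\sigma/2$ of $\xi_*$ and is $O(\delta^2\sigma^{-3/2})$ elsewhere. Hence, by \eqref{eta}, \eqref{flat} and \eqref{close},
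\[
\int\rho\nabla\varphi\cdot\nabla\eta=2\int\chi\Lambda_*f+O(\delta^{2+\theta})=-2\tau\int\chi\Lambda v_s+O(\delta^{2+\theta}).
\]
This proves \eqref{mono}.

\step{Step 4}{The term containing $v_s$.} All norms here are on $B_3$. Let $V=V_{\eps(s),\xi(s)}$, and note that $\|\partial_\eps V\|_2\le C$ and $\|\partial_\xi V\|_2\le C|\log\delta|$. At a good time
\[
v-V_{\eps_*,\xi_*}=\Gamma*(\mu-U_*)+\eta=c(s)+O(\delta^\alpha)\quad\text{uniformly in }B_3,
\]
for some constant $c(s)$. By \eqref{close}, $\|V-V_{\eps_*,\xi_*}\|_2\le C\delta^{1+\theta}$. Moreover $\|\partial_s(v-V)\|_2\le C\gamma|\log\delta|$ at all times. It follows that the constants $c(s)$ lie within $C\delta^\alpha$ of a single constant $\bar c$. Every time is within $C\delta^{2\theta}$ of a good one, so for \emph{all} $s$,
\[
\phi:=v-V-\bar c=\phi_1+\phi_2,\qquad\|\phi_1\|_\infty\le C\delta^\alpha,\quad\|\phi_2\|_2\le C\delta^{1+\theta/2}.
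\]
We have $\|\Lambda\|_1\le C\delta^2|\log\delta|$, $\|\Lambda_s\|_1\le C\gamma\delta|\log\delta|$ and $\|\Lambda_s\|_2\le C\gamma$. Integrating by parts in time therefore gives $\int_0^{s_1}\!\int\chi\Lambda\phi_s=O(\delta^{2+\theta/2})$. By direct computation, $\int\chi\Lambda V_s=-16\pi\eps\dot\eps+O(\delta^2\gamma)$. Hence
\[
\int_0^{s_1}\!\!\int\chi\Lambda v_s=8\pi\big(\eps(0)^2-\eps(s_1)^2\big)+O(\delta^{2+\theta/2})\le C\delta^{2+\theta/2}.
\]

Since $\Phi\le4$, we have $Y(s_1)\le4\delta^\theta(m-8\pi)\le C\delta^{2+\theta}$. So \eqref{mono} gives $Y(0)\le C\delta^{2+\theta/2}$. On the other hand, by \eqref{initial} and \eqref{param}, the disc $B_{\delta^3}$ contributes at least $32\pi-C\delta^4$ to the integral in $Y(0)$, and $B_1\setminus B_{1/2}$ contributes at least $c\kappa\delta^2$. Thus $\kappa\le C\delta^{\theta/2}$.
\end{proof}

\section{Location of the bubbles and proof of Theorem \ref{main}}\label{secend}

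Assume that (i) fails. By Section \ref{secquant}, $\lambda=8\pi k$. Combining Proposition \ref{width} with \eqref{typical},
\begin{equation}\label{SL}
S(t)\le C_K\Big(1+\sup_{[t-1,t]}L\Big)\qquad\text{for }t\in\T_K .
\end{equation}
By Step 1 of Section \ref{secquant} we can fix $K$ so that $\T_K$ fills half of $[T,2T]$ for all $T\ge2$, and then $S(t)\le Ct$ on $\T_K$.

\step{Step 1}{The energy is bounded below.}

\begin{proof}
Proposition \ref{energy} now gives $\int_0^T\D\le C\log T$. Hence $\int_T^{2T}\D\le C$ along some sequence $T\to\infty$. By Chebyshev's inequality there are $t_n\in\T_K$, $t_n\to\infty$, with $\D(t_n)+\int_{t_n-1}^{t_n+3}\D\le C/t_n$. By Step 3 of Section \ref{secquant}, along a subsequence $u(t_n)\rightharpoonup8\pi\sum_{j=1}^k\delta_{x_j}$. Since $\D S$ is bounded at these times, Lemma \ref{virial} shows that the $x_j$ are distinct. By Lemma \ref{expansion}, $\F_\infty=\HH_k(x_1,\dots,x_k)$.
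\end{proof}

\step{Step 2}{The limit points of $u(t)$ form a compact connected set $\mathcal C$ of $k$-tuples of distinct points, on which $\HH_k=\F_\infty$. It contains a critical point.}

\begin{proof}
Now $\int_0^\infty\D<\infty$. By Step 3 of Section \ref{secquant}, every limit point has the form $8\pi\sum_{j=1}^k\delta_{x_j}$, and by \eqref{speed} it is reached along times where $\D\to0$. The set $\mathcal C$ of these tuples is compact and connected, being the limit set of a continuous curve. By Lemma \ref{expansion}, its tuples of distinct points lie in $\{\HH_k=\F_\infty\}$. This level set is compact, because $\HH_k\to-\infty$ at collisions. So these tuples form an open and closed subset of $\mathcal C$, which is nonempty by Step 1.

Finally $\int_T^{2T}\D\to0$, so there are $t_n\in\T_K$, $t_n\to\infty$, with $t_n\D(t_n)\to0$. Then $\D(t_n)S(t_n)\to0$, and Lemma \ref{expansion} gives a critical point in $\mathcal C$.
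\end{proof}

\step{Step 3}{Every element of $\mathcal C$ is critical.}

\begin{proof}
Call $t$ \emph{quiet} if $\D(t)\le1$. By Step 2, at large quiet times Proposition \ref{bubble} applies, at a fixed small scale, near each of the $k$ concentration points. Let $\xi(t)=\{\xi_1,\dots,\xi_k\}$ be the centres of the bubbles and $\eps(t)\to0$ the largest of their widths. As the total mass is $8\pi k$, \eqref{L1} with $s=\eps^\alpha$ gives
\begin{equation}\label{W1}
\Big|\int\phi u-8\pi\sum_j\phi(\xi_j)\Big|\le C\eps^\alpha\|\phi\|_{C^{0,1}} .
\end{equation}
For large $l\in\N$ choose a quiet time $T_l\in[l,l+\frac12]$. Let $\eps_l$ be the supremum of $\eps(t)$ over quiet $t\in[T_l,T_{l+1}]$, and let $d_l=\int_l^{l+6}\D$. Then $\sum d_l<\infty$.

\step{Claim 1}{$\operatorname{dist}(\xi(T_l),\xi(T_{l+1}))\le C(d_l+|\log\eps_l|^{-1})$.}

Let $\sigma=\eps_l^{\alpha/2}$ and $t_0=T_l$. Let $t_{i+1}$ be the first quiet time not before $t_i+\sigma$, or $T_{l+1}$ if that comes earlier. There are at most $2/\sigma$ steps. With $b_i=\int_{t_i}^{t_{i+1}}\D$ we have $\int_{t_i}^{t_{i+1}}\sqrt\D\le\sigma+2b_i$. By \eqref{speed} and \eqref{W1}, the centres move by at most $C(\sigma+b_i)$ in the $i$-th step. If $b_i\ge\sigma$, this is at most $Cb_i$.

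If $b_i<\sigma$, take a chart centred at $\xi_j(t_i)$ and a unit vector $e$. Set $\phi=(x\cdot e)\,\zeta(\log|x|/\log\sigma)$, where $\zeta$ is smooth, vanishes on $(-\infty,0.8]$ and equals $1$ on $[0.9,\infty)$. Then $\phi=x\cdot e$ at $\xi_j(t_{i+1})$, and
\[
|\nabla\phi|\le C,\qquad\|\phi\|_2\le C\sigma^{1.6},\qquad\|\Delta\phi\|_2\le C|\log\sigma|^{-1/2}.
\]
Subtract the identities $\int\phi u=\int(a\phi-\Delta\phi)v+\int\phi\beta+\tau\int\phi v_t$ at the two quiet times. By \eqref{W1}, the displacement is at most $C|\log\sigma|^{-1/2}\int_{t_i}^{t_{i+1}}\sqrt\D+C\sigma^{1.6}$. Summing over $i$ proves the claim.

\step{Claim 2}{There is $t\in[l+4,l+5]$ with $\D(t)S(t)\le Cd_l|\log\eps_l|$.}

Take a quiet $t_*\in[T_l,T_{l+1}]$ with a bubble of width $\eps\ge\eps_l/2$, and centre the coordinates there. On $(t_*,t_*+\eps^2)$ we have $\int\sqrt\D\le\eps\sqrt{d_l}$. So for a fixed small $c_1$ and large $l$, \eqref{L1} and \eqref{speed} show that throughout this interval $B_{2c_1\eps}$ has mass at most $m_0$ and $B_{c_1\eps}$ has mass at least $c$. At half of these times $\eps^2D\le1$, and then $\int_{B_{c_1\eps}}u^2\le C\eps^{-2}$ by Lemma \ref{small}. Hence $u\ge1$ on a fixed fraction of $B_\eps\times(t_*,t_*+\eps^2)$.

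Apply Lemma \ref{positivity} successively with $R=4^i\eps\le1$, $t_1=t_*$ and $t_2\in(t_*+R^2/2,t_*+R^2)$. Each step loses a fixed factor in $\kappa$. So $u\ge\eps^C$ on a subset of $M\times(t_*,t_*+1)$ of measure $c$, and \eqref{Lbound} gives $L\le C|\log\eps_l|$ on $[l+3,l+5]$. For a fixed large $K$ there is $t\in\T_K\cap[l+4,l+5]$ with $\D(t)\le2d_l$. The claim follows from \eqref{SL}.

\medskip

Suppose now that $y\in\mathcal C$ is not critical, and let $\mathcal N$ be a compact neighbourhood of $y$ without critical points. For large $l$ with $\xi(T_l)\in\mathcal N$ we have $d_l|\log\eps_l|\ge c$. Otherwise Claim 2, \eqref{speed} and Lemma \ref{expansion} would give a critical point in $\mathcal N$. For these $l$, Claim 1 bounds $\operatorname{dist}(\xi(T_l),\xi(T_{l+1}))$ by $Cd_l$, which is summable. As $\xi(T_l)$ accumulates at $y$, it eventually stays in $\mathcal N$. So $\mathcal C\subset\mathcal N$, contradicting Step 2.
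\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{remark}\label{occurs}
For $\lambda=8\pi$ all solutions on a closed surface are global. Indeed $\F$ is bounded below by the Moser--Trudinger inequality. On a bounded interval of existence, \eqref{Lbound} then bounds $L$, so by Jensen's inequality small balls have mass at most $8\pi-c$. Now \eqref{HLS} bounds $\int u\log u$, and Lemma \ref{epsreg} bounds $u$. On the round sphere, with $h$ a strictly increasing function of the height, \eqref{MF} has no solution for $\lambda=8\pi$ \cite{KW}. In this case every solution of \eqref{KS} satisfies (ii).
\end{remark}

\appendix
\section{Proofs of Lemmas \ref{moser} and \ref{epsreg}}

\begin{proof}[Proof of Lemma \ref{moser}]
As in \cite{NU}, the point is that the large part of the divergence of the drift has a good sign: $\Delta v\le|f|$. Rescale to $R=1$, so that $\int\|f\|_2^2\,dt\le C$. Let $\chi$ be a space-time cutoff and $z=\chi^2\psi$. Testing with $\chi^4\psi$ gives
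\[
\frac12\frac d{dt}\int z^2+\int|\nabla z|^2\le\frac12\int|f|z^2+2\int|\nabla\chi||\nabla v|z^{3/2}\psi^{1/2}+C\int(|\nabla\chi|^2+|\chi_t|)\psi^2 .
\]
The first term on the right is at most $C\|f\|_2\|z\|_2\|z\|_{H^1}$. The second is at most $C\|\nabla\chi\|_\infty\|\nabla v\|_{3/2}\|z\|_{18}^{3/2}\|\psi\|_{L^2(\operatorname{supp}\chi)}^{1/2}$. By the inequalities of Sobolev, Young and Gronwall,
\[
\sup_t\int z^2+\iint|\nabla z|^2\le C\big(1+\|\nabla\chi\|_\infty^4+\|\chi_t\|_\infty\big)\iint_{\operatorname{supp}\chi}\psi^2 .
\]
All powers $\psi^q$, $q\ge1$, are subsolutions too, so Moser's iteration \cite{Mos} gives the local bound. The same computation on $M$ with $\chi=1$ gives the $L^2$ bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{epsreg}]
Let $(x_1,t_1)$ maximize $(s-t+r^2)u(x,s)$ on $M\times[t-r^2,t]$, and suppose that the maximum exceeds a large constant $C_1$. Put $\varrho=u(x_1,t_1)^{-1/2}\le r/\sqrt{C_1}$. Then $u\le2\varrho^{-2}$ on $M\times[t_1-\varrho^2,t_1]$. Rescale parabolically by $\varrho$ around $(x_1,t_1)$.

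On the unit backward cylinder we now have $u\le2$ and $u(0,0)=1$. By Lemma \ref{weak}, $\nabla v$ is bounded in $L^1$ and $\tau\omega v_t-\Delta v$ is bounded in $L^5$. The parabolic Poincar\'e inequality and interior $L^5$ estimates bound $|\nabla v|$ on a smaller cylinder. There $u$ solves a linear equation in divergence form with bounded coefficients, so $1=u(0,0)\le C\iint u\le Cm_1$. This is false for small $m_1$.
\end{proof}

\end{document}
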